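\documentclass[11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\W}{\mathbb W}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\bm}{\mathbf m}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\var}{\operatorname{var}}

\begin{document}
\title[Parabolic measure in time-dependent domains]{Parabolic measure and the $L^p$ Dirichlet problem for sub-Riemannian heat operators and Kolmogorov operators in time-dependent domains}
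\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L=\sum X_j^2+X_0$ be a left-invariant homogeneous H\"ormander operator. The main examples are the heat operator of a Carnot group and the Kolmogorov operator. In the domain above an intrinsic Lipschitz graph, which may depend on all the variables, we determine the Lebesgue decomposition of the $L$-parabolic measure with respect to the horizontal perimeter. The absolutely continuous part is the restriction to the set where a Jones square function of the graph is finite. We also prove that the Dirichlet problem is solvable in $L^p$ for some $p<\infty$ if and only if this square function satisfies a Carleson condition.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the Dirichlet problem, in rough domains that move with time, for the operator
\begin{equation}\label{L}
L=\sum_{j=1}^mX_j^2+X_0 .
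\end{equation}
The $X_j$ are left-invariant vector fields on a simply connected nilpotent Lie group $\G$ with graded Lie algebra $\mathfrak g=V_1\oplus\dots\oplus V_\iota$, $[V_i,V_j]\subset V_{i+j}$. We assume that $X_1,\dots,X_m$ is a basis of $V_1$, that $X_0\in V_2$, and that $X_0,\dots,X_m$ generate $\mathfrak g$. By H\"ormander's theorem \cite{H}, $L$ and its adjoint $L^*=\sum X_j^2-X_0$ are hypoelliptic. We also assume $m\ge1$ and $Q=\sum k\dim V_k\ge3$.

Two examples motivate this setting. The first is the heat operator $\sum X_j^2-\pa_t$ on $\G=\G_0\times\R$, where $\G_0$ is a Carnot group of any step. The second is the Kolmogorov operator $\Delta_v+v\cdot\nabla_x-\pa_t$ of kinetic theory, on the Galilean group. The question we address is the following. \emph{For which domains is the parabolic measure of $L$ absolutely continuous, and for which can the Dirichlet problem be solved with data in $L^p$?}

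For the classical heat equation the question has a long history. Fabes and Salsa \cite{FS} extended Dahlberg's theorem \cite{D} to Lipschitz cylinders. Hunt had conjectured that absolute continuity holds above every graph that is Lipschitz in space and $\frac12$-H\"older in time, and Kaufman and Wu \cite{KW} showed that this is false. Lewis and Murray \cite{LM} proved $L^p$ solvability, for some $p$, when the graph has in addition half a time derivative in BMO; see also \cite{HL1}. That this condition is necessary was proved three decades later by Bortz, Hofmann, Martell and Nystr\"om \cite{BHMN}.

Much less is known for degenerate evolution equations. Building on the stationary theory in \cite{LU}, \cite{CGN}, Garofalo and Munive \cite{GM} obtained reverse H\"older inequalities for the Poisson kernel of sub-Riemannian heat operators. Their domains are cylinders over smooth NTA domains with an outer ball condition and Ahlfors regular perimeter. For the Kolmogorov operator, Nystr\"om \cite{N} proved the $A_\infty$ property above graphs which satisfy a Carleson condition and are independent of one of the position variables; see also \cite{LN}. Stationary problems on rough domains of the Heisenberg groups are treated in \cite{OV} and in the recent preprints \cite{P1}, \cite{P2}. We know of no earlier result on absolute continuity for sub-Riemannian heat operators in rough time-dependent domains, and of no necessary condition in either of our two examples.

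We answer the question for all the operators \eqref{L} and all intrinsic Lipschitz graphs. Fix a left-invariant distance $d$ on $\G$ which is homogeneous under the dilations $\delta_r$, see \cite{HS}, and denote its balls by $B(z,r)$. Put $Y=X_1$ and normalize $d$ so that $d(z,ze^{tY})=|t|$. Let $x_1,\dots,x_m$ be the exponential coordinates dual to $X_1,\dots,X_m$. An \emph{affine function} is one of the form $\ell=c+\sum_{j=1}^m a_jx_j$. Each point of $\G$ is uniquely a product $we^{yY}$, with $y\in\R$ and $w$ in the subgroup $\W=\{x_1=0\}$.

\begin{definition}\label{D:lip}
Let $f:\W\to\R$ be continuous, and set
\[
\Om=\{we^{yY}:y>f(w)\},\qquad\Sigma=\pa\Om .
\]
We call $\Om$ a \emph{Lipschitz domain} if there is $\kappa\in(0,1)$ such that $\dist(\xi e^{tY},\Sigma)\ge\kappa|t|$ for all $\xi\in\Sigma$ and $t\in\R$.
\end{definition}

This is the cone condition of Franchi, Serapioni and Serra Cassano \cite{FSS}. For the classical heat equation it gives the domains of Hunt's conjecture. Let $\sigma$ be the image on $\Sigma$ of the Haar measure of $\W$. It is comparable to the horizontal perimeter, see \eqref{nu}, and so, for a cylinder, to the measure $d\sigma_X\times dt$ of \cite{GM}. We write $\Delta(\xi,r)=\Sigma\cap B(\xi,r)$.

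\begin{definition}\label{D:beta}
For $\xi\in\Sigma$ and $r>0$ let
\[
\beta(\xi,r)^2=\inf\Big\{\frac1{r^{Q+1}}\int_{\Delta(\xi,r)}\ell^2\,d\sigma:\ \ell\text{ affine},\ Y\ell=1\Big\},\qquad
J(\xi)=\int_0^1\beta(\xi,r)^2\,\frac{dr}r,
\]
and put $\cR=\{\xi\in\Sigma:J(\xi)<\infty\}$. We say that $\Sigma$ is \emph{regular} if
\begin{equation}\label{carl}
\sup_{\xi_0\in\Sigma,\ R>0}\ \frac1{R^{Q-1}}\int_{\Delta(\xi_0,R)}\int_0^R\beta(\xi,r)^2\,\frac{dr}r\,d\sigma(\xi)<\infty .
\end{equation}
\end{definition}

Thus $\beta$ measures how far $f$ is from an affine function of $x_2,\dots,x_m$. Denote by $\omega^z$ the $L$-parabolic measure of $\Om$ with pole $z$, so that $u_g(z)=\int g\,d\omega^z$ solves the Dirichlet problem with datum $g$. Our first result is in the spirit of the planar theorem of Bishop and Jones \cite{BJ}.

\begin{thm}\label{T1}
Let $\Om$ be a Lipschitz domain. For every $z\in\Om$, the restriction of $\omega^z$ to $\cR$ is absolutely continuous with respect to $\sigma$, and its restriction to $\Sigma\setminus\cR$ is singular with respect to $\sigma$. Moreover, a Borel subset of $\cR$ is $\sigma$-null if and only if it is $\omega^z$-null for every $z\in\Om$.
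\end{thm}

The second result is the scale invariant counterpart of the first. Let
\[
N(u)(\xi)=\sup\{|u(z)|:z\in\Om,\ d(z,\xi)<2s(z)\},\qquad\text{where } s(we^{yY})=y-f(w).
\]

\begin{thm}\label{T2}
For a Lipschitz domain $\Om$ the following are equivalent.
\begin{itemize}
\item[(i)] $\Sigma$ is regular.
\item[(ii)] For some $p\in(1,\infty)$ one has $\|N(u_g)\|_{L^p(\sigma)}\le C\|g\|_{L^p(\sigma)}$ for all $g\in C_c(\Sigma)$.
\item[(iii)] One has $\omega^z=k^z\sigma$ for every $z\in\Om$ and, for some $p>1$,
\[
\Big(\frac1{r^{Q-1}}\int_{\Delta(\xi,r)}(k^z)^p\,d\sigma\Big)^{1/p}\le\frac C{r^{Q-1}}\int_{\Delta(\xi,2r)}k^z\,d\sigma
\]
whenever $\xi\in\Sigma$, $r>0$ and $z\in\Om\setminus B(\xi,4r)$.
\end{itemize}
In this case, for all sufficiently large $p<\infty$ and all $g\in L^p(\sigma)$, the function $u_g$ solves $Lu_g=0$, satisfies the estimate in {\rm(ii)}, and converges nontangentially to $g$ at $\sigma$-almost every point.
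\end{thm}

In our two examples, data that vanish for $t\le0$ produce solutions that vanish for $t\le0$, so Theorem \ref{T2} also solves the initial-Dirichlet problem. For the classical heat equation it gives new proofs of the results of \cite{LM} and \cite{BHMN} quoted above. For the Kolmogorov operator it gives $L^p$ solvability without the independence assumption of \cite{N}, and shows that the Carleson condition is necessary. Since (i) involves neither the operator nor the choice of a side, we also see that solvability for $L$ in $\Om$ implies solvability for $L^*$, and in $\G\setminus\overline\Om$, possibly with another exponent.

In the higher Heisenberg groups, (i) becomes a condition on the time dependence alone. It is the analogue of having half a time derivative in BMO.

\begin{corollary}\label{C:heis}
Let $L$ be the heat operator on $\mathbb H^n\times\R$, $n\ge2$, and let $\Om$ be the Lipschitz domain above the graph of $f=f(w,t)$. The Dirichlet problem is solvable in $L^p$ for some $p<\infty$ if and only if, for all $\xi\in\Sigma$ and $R>0$,
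\begin{equation}\label{half}
\int_{\Delta(\xi,R)}\int_{-R^2}^{R^2}\frac{|f(w,t+h)-f(w,t)|^2}{h^2}\,dh\,d\sigma\le CR^{2n+3}.
\end{equation}
\end{corollary}

We consider only graphs in homogeneous groups, and we do not determine the range of $p$. In particular our theorems do not contain those of \cite{GM}, whose bounded domains may have characteristic points.

The Euclidean proofs do not carry over. The argument of \cite{BHMN} differentiates the equation and studies the level sets of the Green function, whereas here $X_ju$ is in general not a solution. In the opposite direction, the doubling property of $\omega^z$ and the boundary comparison principle are not known in our generality. We use neither.

To prove that a finite square function gives absolute continuity, we multiply a regularized distance by the exponential of a truncated square function. Up to a horizontal divergence and a controlled error, the product is a subsolution of $L^*$, and we test it against the logarithm of a solution. The integrations by parts in the transversal direction descend from \cite{HL2} and \cite{KP}, and the use of the logarithm from Moser. For the converse we regard the Green function as the solution of a one-phase free boundary problem. As in De Silva's work \cite{DeS}, its linearization is a Neumann problem. We prove an excess decay estimate whose error is a sum of martingale differences of $\omega^z$, and is therefore square summable, compare \cite{FKP}. The flat balls needed to start the decay are found at points where $\Sigma$ is touched by a smooth graph, following an idea of Caffarelli \cite{Ca}.

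The paper is organized as follows. Sections \ref{S:pre} and \ref{S:dir} collect the facts from geometry and potential theory that we need. Section \ref{S:low} bounds the parabolic measure from below where the square function is bounded. Section \ref{S:green} bounds the square function where the parabolic measure is comparable to $\sigma$. The results stated above are deduced in Section \ref{S:rh}.

\section{Preliminaries}\label{S:pre}

Unless otherwise indicated, $c$ and $C$ are positive constants depending only on $\G,L,d,\kappa$, and $a\approx b$ means $cb\le a\le Cb$. Our definitions are invariant under left translations and dilations, and we often use this to move a given ball to $B(0,1)$. We write $\nabla u=(X_1u,\dots,X_mu)$ and $\dv\Phi=\sum_{j=1}^mX_j\Phi_j$. An \emph{operator of degree $k$} is a left-invariant differential operator which is homogeneous of degree $k$. Those of degree at least two annihilate affine functions. Every $W\in V_k$ is a homogeneous noncommutative polynomial of degree $k$ in $X_0,\dots,X_m$, where $X_0$ has degree two. Since $L^*$ is again of the form \eqref{L}, all statements about $L$ apply to it.

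\subsection{Lipschitz domains}
Write $z=\pi(z)e^{s(z)Y}$ with $\pi(z)\in\Sigma$. In these coordinates the Haar measure is $d\sigma\,ds$, and
\[
\kappa|s(z)|\le\dist(z,\Sigma)\le|s(z)|.
\]
If $\xi\in\Sigma$ and $z\in B(\xi,r)$, then $|s(z)|\le r/\kappa$ and $\pi(z)\in\Delta(\xi,2r/\kappa)$. Comparing volumes we find $\sigma(\Delta(\xi,r))\approx r^{Q-1}$. Clearly
\begin{equation}\label{mono}
\beta\le C,\qquad\beta(\xi,r)^2\le(r'/r)^{Q+1}\beta(\xi',r')^2\quad\text{if }\Delta(\xi,r)\subset\Delta(\xi',r').
\end{equation}

In the sense of distributions $Y\one_\Om=\sigma$. Let $Y'=Y\pm cX_j$, with $1\le j\le m$ and $c$ so small that $d(e^{-Y'},e^{-Y})<\kappa$. Then $\xi e^{-tY'}\notin\overline\Om$ for $\xi\in\Sigma$ and $t>0$. Hence the flow of $Y'$ cannot leave $\Om$, and $Y'\one_\Om\ge0$. It follows that
\begin{equation}\label{nu}
\nabla\one_\Om=\nu\,\sigma,\qquad1\le|\nu|\le C .
\end{equation}

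If $0\in\Sigma$, then
\[
\kappa|f(w)|\le d(0,w),\qquad\kappa|f(w')-f(w)|\le d(w'e^{f(w)Y},we^{f(w)Y}).
\]
So every sequence of such domains with the same $\kappa$ has a subsequence whose defining functions converge locally uniformly to that of a Lipschitz domain. This is what we mean by convergence of domains.

\subsection{Dyadic cubes}
By \cite[Theorem 4.1]{HK}, $\Sigma$ carries finitely many dyadic systems with the following properties. Each system is a nested sequence of Borel partitions of $\Sigma$ into cubes, whose sides $l(I)$ form a geometric progression. Each cube contains, and is contained in, a surface ball of radius $\approx l(I)$. Each surface ball of radius $r$ lies in a cube of side $\approx r$ from one of the systems.

\subsection{Interior estimates}
By \cite[Theorem 2.1]{F} there is a function $\Gamma$, smooth off the origin and homogeneous of degree $2-Q$, with $L^*\Gamma=-\delta_0$, where $\delta_0$ is the Dirac mass. Its convolutions with test functions vanish at infinity, so the weak maximum principle gives $\Gamma\ge0$.

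\begin{lemma}\label{L:int}
Let $u$ be smooth in $B=B(z,r)$. If $u\ge0$ and $Lu\ge0$, then $u(z)\le Cr^{-Q}\int_Bu$. If $Lu=0$ and $P$ is an operator of degree $k\ge0$, then
\[
|Pu(z)|\le C_Pr^{-k-Q}\int_B|u|,\qquad\operatorname*{osc}_{B(z,cr)}u\le Cr^{1-Q}\int_B|\nabla u| .
\]
\end{lemma}

\begin{proof}
Let $r=1$, and let $\chi\ge0$ be a cutoff supported in $B(0,1/2)$ and equal to $1$ near $0$. Then $L^*(\chi\Gamma)=\psi-\delta_0$ with $\psi\in C_c^\infty$. For $z'$ near $z$,
\[
u(z')=\int u(z'\zeta)\psi(\zeta)\,d\zeta-\int(Lu)(z'\zeta)(\chi\Gamma)(\zeta)\,d\zeta .
\]
This gives the first two estimates. If $Lu=0$ and $W\in\mathfrak g$, then $Wu(z')$ is the integral of $((\operatorname{Ad}_{\zeta^{-1}}W)u)(z'\zeta)\psi(\zeta)$. Since $X_0u=-\sum X_j^2u$, every element of $\mathfrak g$ acts on $u$ as $\sum_{j=1}^mP_jX_j$, with $P_j$ left-invariant. Integrating the $P_j$ by parts we get $|Wu(z')|\le C_W\int_B|\nabla u|$, and the last estimate follows.
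\end{proof}

\section{The Dirichlet problem and the Green function}\label{S:dir}

Let $Z_t$ be the diffusion generated by $L$, let $\mathbb P_z$ be its law when $Z_0=z$, and let $\tau$ be the exit time from $\Om$. The parabolic measure is $\omega^z(E)=\mathbb P_z(Z_\tau\in E)$. For bounded Borel $g$, the function $u_g$ is a smooth solution of $Lu=0$; see \cite{Bo} for the potential theory of these operators.

We use one consequence of the Stroock--Varadhan support theorem \cite{SV}. For small $T$, the controlled path $t\mapsto\exp t(X_0-aY/T)$, $0\le t\le T$, is uniformly close to the segment from $0$ to $e^{-aY}$. By invariance we obtain:
\begin{itemize}
\item[(S)] Given $a,\ve>0$ there is $c>0$ with the following property. For all $z\in\G$, $r>0$ and $0\le t\le ar$, with $\mathbb P_z$-probability at least $c$ the diffusion reaches $B(ze^{-tY},\ve r)$ without leaving the $\ve r$-neighborhood of the segment from $z$ to $ze^{-tY}$.
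\end{itemize}

\begin{lemma}\label{L:dec}
One has $\tau<\infty$ almost surely. There is $\alpha\in(0,1)$ such that, for $z\in\Om$, $\xi\in\Sigma$ and $r>0$,
\begin{gather}
\omega^z(\Sigma\setminus\Delta(\xi,r))\le C(d(z,\xi)/r)^\alpha,\label{decay}\\
\mathbb P_z\big(Z\text{ meets }\overline B(\xi,r)\text{ before time }\tau\big)\le2\,\omega^z(\Delta(\xi,Cr)).\label{hit}
\end{gather}
\end{lemma}

\begin{proof}
If $z\in\overline B(\xi,r)$ and $t=(1+1/\kappa)r$, the ball $B(ze^{-tY},\kappa r)$ lies outside $\overline\Om$. By (S), with probability at least $c$ the diffusion reaches the concentric ball of half the radius before leaving $B(\xi,Cr)$. It leaves every ball in finite time, since $x_1(Z_t)$ is a Brownian motion. Iteration gives $\tau<\infty$ and \eqref{decay}. The strong Markov property then gives \eqref{hit}.
\end{proof}

The next lemma replaces Harnack chains.

\begin{lemma}\label{L:prop}
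There is $c_0>0$ with the following property. For $z_0\in\Om$ and $r=s(z_0)$ there is $\xi_1\in\Delta(\pi(z_0),Cr)$ such that every solution $u\ge0$ of $Lu=0$ in $\Om$ satisfies
\[
u(z_0)\ge c(\ve)\inf_{B(z,\ve r)}u\qquad\text{if }z\in B(\xi_1,c_0r)\text{ and }B(z,2\ve r)\subset\Om .
\]
\end{lemma}

\begin{proof}
Let $z_0=0$ and $r=1$. The occupation measure of the diffusion killed on leaving $B_0=B(0,\kappa/2)\subset\Om$ solves the adjoint equation in $B_0\setminus\{0\}$. It therefore has a smooth density there, which is positive in some ball $B(z_1,2a)$ independent of $\Om$. By compactness, each ball of radius $\ve'<a$ centered in $B(z_1,a)$ is reached inside $B_0$ with probability at least $c(\ve')$.

Put $\xi_1=\pi(z_1)$. If $c_0$ is small, then $z'=ze^{s(z_1)Y}\in B(z_1,a)$. The segment from $z'$ to $z$ stays at distance at least $2\kappa\ve$ from $\Sigma$. Take $\ve'$ small in terms of $\ve$, and apply (S) from the point at which the diffusion reaches $B(z',\ve')$. We find that it reaches $B(z,\ve)$ before time $\tau$ with probability at least $c(\ve)$. This suffices, since $u(Z_t)$ is a nonnegative local martingale on $[0,\tau)$.
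\end{proof}

The Green function $G$ with pole $z_0$ is the expected occupation measure of $(Z_t)_{t<\tau}$ under $\mathbb P_{z_0}$. Apply Dynkin's formula to the convolution of a bump function with the fundamental solution of $L$. It shows that the expected time spent in a ball of radius $r$ is at most $Cr^2$, from any starting point. By \eqref{hit},
\begin{equation}\label{occ}
G(B(\xi,r))\le Cr^2\omega^{z_0}(\Delta(\xi,Cr)),\qquad\xi\in\Sigma.
\end{equation}
Dynkin's formula also gives
\begin{equation}\label{riesz}
\int G\,L\phi=\int\phi\,d\omega^{z_0},\qquad\phi\in C_c^\infty(\G\setminus\{z_0\}).
\end{equation}
Thus $G$ is a smooth solution of $L^*G=0$ in $\Om\setminus\{z_0\}$. It vanishes off $\Om$.

\begin{lemma}\label{L:green}
After decreasing $\alpha$, for $\xi\in\Sigma$ and $0<r\le R\le\dist(z_0,\Sigma)/4$ one has
\begin{gather}
c\,\omega^{z_0}(\Delta(\xi,r/2))\le r^{Q-2}\sup_{B(\xi,r)}G\le C\omega^{z_0}(\Delta(\xi,Cr)),\label{cfms}\\
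\sup_{B(\xi,r)}G\le C(r/R)^\alpha\sup_{B(\xi,R)}G.\label{hold}
\end{gather}
Moreover, in $\G\setminus\{z_0\}$ the distributional gradient of $G$ is $\one_\Om\nabla G\in L^2_{loc}$, and for test functions $\phi$ supported there
\begin{equation}\label{energy}
2\int|\nabla G|^2\phi=\int G^2L\phi .
\end{equation}
\end{lemma}

\begin{proof}
The first inequality in \eqref{cfms} is \eqref{riesz} for a cutoff function. By averaging left translates of $G$ we obtain smooth functions $G_n\ge0$ with $L^*G_n\ge0$ away from the pole. They converge to $G$ pointwise off $\Sigma\cup\{z_0\}$. Lemma \ref{L:int} and \eqref{occ} now give the second inequality.

For large $n$, $G_n$ vanishes on any given compact subset of $\G\setminus\overline\Om$. The first step of the proof of Lemma \ref{L:dec}, applied to the diffusion of $L^*$, therefore gives $\sup_{B(\xi,r)}G\le(1-c)\sup_{B(\xi,Cr)}G$ when $Cr\le R$. This proves \eqref{hold}. In particular $G$ is continuous across $\Sigma$.

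Let $\Psi_n$ be smooth convex functions vanishing near $0$, with $\Psi_n''\uparrow2$ on $(0,\infty)$. Then $\Psi_n(G)$ is smooth away from the pole, and $L^*\Psi_n(G)=\Psi_n''(G)|\nabla G|^2$. In the limit we get \eqref{energy}. The assertion on the gradient follows because $\Psi_n'(G)\to2G$.
\end{proof}

\section{A lower bound for the parabolic measure}\label{S:low}

\begin{proposition}\label{P:low}
There is $C_0\ge1$ such that, given $\theta,M>0$, one can find $c=c(\theta,M)>0$ with the following property. Let $E\subset\Sigma$ be closed, and let $F\subset\Delta(\xi_0,R)\setminus E$ be a Borel set with $\sigma(F)\ge\theta R^{Q-1}$ and
\[
\int_{\min\{\dist(\xi,E),R\}}^R\beta(\xi,r)^2\,\frac{dr}r\le M,\qquad\xi\in F .
\]
Then $\omega^z(\Sigma\setminus E)\ge c$ at some $z\in B(\xi_0,C_0R)$ with $s(z)\ge cR$.
\end{proposition}

We may assume that $\xi_0=0$, $R=1$ and $E\ne\varnothing$.

\subsection{A regularized distance}
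Choose $t_0\in(0,1)$ so that $\dist(\cdot,E)\ge t_0$ on at least half of $F$, and discard the rest of $F$. Put $D=\max\{t_0,\dist(\cdot,E)\}$ and
\begin{gather*}
\Theta(\xi,r)=r^{1-Q}\int_{\Delta(\xi,r)}\min\{1,D/r\}\,d\sigma,\\
b(\xi,r)=\frac12\int_r^\infty\Big(\frac rt\Big)^{1/2}\min\{1,\beta(\xi,t)^2+\Theta(\xi,t)\}\,\frac{dt}t .
\end{gather*}
The function $\Theta$ satisfies the same inequality \eqref{mono} as $\beta^2$ when $r\le r'$. Hence $c\beta^2\le b\le1$, and
\begin{equation}\label{b}
(r/r')^{Q+1}b(\xi,r)\le b(\xi,r')\le(r'/r)^{1/2}b(\xi,r),\qquad r\le r'.
\end{equation}
For the same reason $b(z):=b(\pi(z),s(z))$ varies by a bounded factor on each Whitney ball $B_z=B(z,\kappa s(z)/2)$. Also $b\ge c$ where $s\le t_0$.

If $r\ge D(\xi)$ and $\zeta\in\Delta(\xi,r)$, then $r\ge D(\zeta)/2$. By Fubini's theorem,
\[
\int_F\int_{\min\{D(\xi),1\}}^1\Theta(\xi,r)\,\frac{dr}r\,d\sigma(\xi)\le C\int_{\Delta(0,2)}\int_{D(\zeta)/2}^\infty\frac{D(\zeta)}{r^2}\,dr\,d\sigma(\zeta)\le C.
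\]
After discarding at most half of $F$ once more, we have $\sigma(F)\ge\theta/4$ and
\begin{equation}\label{bsum}
\int_{\min\{D(\xi),1\}}^1b(\xi,r)\,\frac{dr}r\le C(\theta,M),\qquad\xi\in F .
\end{equation}

For functions on $\Om$, write $g\in\cO(a)$ if $g$ is smooth and $|Pg|\le C_Ps^{-k}a$ for every operator $P$ of degree $k\ge0$. Take a Whitney partition of unity $\varphi_i\in\cO(1)$, with $\varphi_i$ supported in $B(z_i,r_i)$, $r_i=cs(z_i)$, and with bounded overlap. Let $\varphi\ge0$ be a smooth function of integral one, supported in $B(0,1)$, with $\varphi(\zeta^{-1})=\varphi(\zeta)$. Define
\[
Tg(z)=\sum_i\varphi_i(z)\int g(z\,\delta_{r_i}\zeta)\varphi(\zeta)\,d\zeta .
\]
Then $Tg(z)$ is an average of $g$ over $B_z$, one has $Tg\in\cO(s^{-Q}\int_{B_z}|g|)$, and $T\ell=\ell$ for affine $\ell$.

Set $\rho=Ts$, so that $\rho\approx s$ and $\rho\in\cO(s)$. If $Y\ell=1$, then $\ell=s+\ell\circ\pi$, hence $\rho-\ell=-T(\ell\circ\pi)$. At a given point $z$ we optimize $\ell$ as in the definition of $\beta(\pi(z),Cs(z))$. This gives
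\begin{equation}\label{rho}
e:=Y\rho-1\in\cO(b^{1/2}),\qquad P\rho\in\cO(b^{1/2}s^{1-k})\quad\text{if $P$ has degree }k\ge2 .
\end{equation}

\subsection{An approximate adjoint subsolution}

\begin{lemma}\label{L:weight}
Let $A\ge1$ and $q=\min\{1,Ab\}$. There are smooth functions $H,U$ and a smooth field $\Phi=(\Phi_1,\dots,\Phi_m)$ in $\Om$ such that, in a strip $\{0<s<h_0\}$,
\begin{gather}
c\exp\Big(-C\int_{s(z)}^1q(\pi(z),r)\frac{dr}r\Big)\le H(z)\le1,\qquad YH\approx qH/s,\label{H}\\
U\approx sH,\qquad|\nabla U|\le CH,\qquad|\Phi|\le Cq^{1/2}H,\label{U}\\
L^*U-\dv\Phi\ge(2c_1q-C_1b)H/s.\label{sub}
\end{gather}
All the constants, including $h_0$ and $0<c_1\le C_1$, are independent of $A$.
\end{lemma}

\begin{proof}
The function $q$ satisfies \eqref{b} and varies by a bounded factor on Whitney balls, uniformly in $A$. Let $\ve\in(0,1)$ be chosen at the end; until then constants are independent of it. Put
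\[
\tilde q=T(qs^{-1}\one_{\{s\le1\}}),\qquad S(z)=\int_0^\infty\tilde q(ze^{tY})\,dt,\qquad H=\exp(-\ve S).
\]
Then $YH=\ve\tilde qH$, and $\tilde q\approx q/s$ for $s<h_0$. This gives \eqref{H} once $\ve$ is fixed.

Let $P$ have degree $k\ge1$. Applying $P$ to $\tilde q(\,\cdot\,e^{tY})$ gives the finite sum $\sum_i\frac{(-t)^i}{i!}((\operatorname{ad}_Y^iP)\tilde q)(ze^{tY})$. By \eqref{b} its size is at most $C_P(s+t)^{-k-1/2}s^{-1/2}q(z)$. Therefore $|PS|\le C_Pqs^{-k}$, and so $|PH|\le C_P\ve qHs^{-k}$.

Put $\eta=b^{1/2}+\ve q$. We write $g\equiv0$ if
\[
g=\dv\Phi+L^*\Phi_0+g_0,\qquad\Phi\in\cO(\eta H),\quad\Phi_0\in\cO(\eta Hs),\quad|g_0|\le Cb^{1/2}\eta H/s .
\]
If $W\in V_k$ and $g\in\cO(\eta Hs^{k-1})$, then $Wg\equiv0$. Indeed, $W$ is a combination of words in $X_0,\dots,X_m$, and an initial $X_0$ can be replaced by $\sum X_j^2-L^*$.

Call $g$ \emph{slow} if $g\in\cO(H)$ and $Wg\in\cO(\eta Hs^{-k})$ for all $k$ and all $W\in V_k$. The functions $H$ and $g_j=HX_j\rho$, $1\le j\le m$, are slow. We claim that, for slow $g$ and $W\in V_k$,
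\begin{align}
\rho^{k-1}Wg&\equiv0,\qquad g\rho^{k-2}W\rho\equiv0&&\text{if }k\ge2,\label{r1}\\
Wg&\equiv(W\rho)\,Yg&&\text{if }k=1.\label{r2}
\end{align}
To see this we use the identities
\begin{align*}
Y(\rho^kWg)-W(\rho^kYg)&=k\rho^{k-1}\big((1+e)Wg-W\rho\,Yg\big)+\rho^k[Y,W]g,\\
Y(g\rho^{k-1}W\rho)-W(g\rho^{k-1}e)&=(k-1)g\rho^{k-2}W\rho+\rho^{k-1}(Yg\,W\rho-eWg)+g\rho^{k-1}[Y,W]\rho,
\end{align*}
the second only for $k\ge2$. By \eqref{rho} the left-hand sides are $\equiv0$. Since $[Y,W]\in V_{k+1}$, the last term of each line is $\equiv0$ by downward induction on $k$. The term $\rho^{k-1}eWg$ is bounded by $Cb^{1/2}\eta H/s$, and so is $\rho^{k-1}W\rho\,Yg$ when $k\ge2$. This proves \eqref{r1} and \eqref{r2}.

We now compute
\begin{align*}
L^*(\rho H)&=\sum_jX_jg_j+\dv(\rho\nabla H)-HX_0\rho-\rho X_0H\\
&\equiv\sum_jX_j\rho\,Yg_j=|\nabla\rho|^2YH+\sum_jg_j\big(X_je+[Y,X_j]\rho\big)\equiv|\nabla\rho|^2YH .
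\end{align*}
The last step uses \eqref{r1} and $g_jX_je=X_j(g_je)-eX_jg_j$. Thus
\[
L^*(\rho H)=|\nabla\rho|^2YH+\dv\Phi+L^*\Phi_0+g_0,
\]
with $\Phi,\Phi_0,g_0$ as above. Since $\eta\le2q^{1/2}$, the bound for $\Phi$ in \eqref{U} holds.

Fix a smooth function $\psi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\chi_\ve=\psi(\ve^{-2}Tb)\in\cO(1)$ and $U=\rho H-\chi_\ve\Phi_0$. On the support of $\chi_\ve$ we have $\eta\le C\ve$, so \eqref{U} holds for small $\ve$. On the support of $1-\chi_\ve$ we have $b\ge c\ve^2$, so
\[
|L^*((1-\chi_\ve)\Phi_0)|\le C\ve^{-2}bH/s .
\]
Finally, $|\nabla\rho|^2\ge1-Cb^{1/2}$ and $b^{1/2}\eta\le2b+\ve^2q$. Hence, for $s<h_0$,
\[
L^*U-\dv\Phi\ge(c\ve q-C\ve^2q-C\ve^{-2}b)H/s .
\]
Fixing $\ve$ small enough we obtain \eqref{sub}.
\end{proof}

The negative term in \eqref{sub} is dominated by the positive one at a higher point of the same $Y$-line. Fix such a line and regard all functions as functions of $s$. Let $K=C_1/c_1$. By \eqref{H} there is $\Lambda>1$, independent of $A$, such that $H(\Lambda s)\ge KH(s)$ whenever $q=1$ on $[s,\Lambda s]$ and $\Lambda s<h_0$. We now fix $A=K\Lambda^{Q+1}$. By \eqref{b}, $q\ge\min\{1,Kb(s)\}$ on $[s,\Lambda s]$. Since $H$ is increasing, distinguishing the cases $Kb(s)\le1$ and $Kb(s)>1$ gives
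\begin{equation}\label{shift}
C_1(bH)(s)\le c_1(qH)(\Lambda s),\qquad(bH)(s)\le(qH)(s')\quad\text{for }s\le s'\le\Lambda s<h_0 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{P:low}]
Choose $\chi(we^{yY})=\chi_0(w)$, with $\chi_0\in C_c^\infty(\W)$ and $0\le\chi_0\le1$, so that $\chi=1$ on $B(0,1)$. Choose $C_0$ so that $B(0,C_0)$ contains $\operatorname{supp}\chi\cap\{0<s<1\}$. Let $u(z)=\omega^z(\Sigma\setminus E)$. Suppose that, for a small $h>0$ and a large $n$,
\begin{equation}\label{contra}
u\le\exp(-n)\qquad\text{in }B(0,C_0)\cap\{s\ge h/\Lambda\}.
\end{equation}
We shall reach a contradiction for values of $h,n$ that depend only on $\theta,M$.

Put $v=n^{-1}\log(1+u\exp n)$. Then $0\le v\le2$ and $Lv=-n|\nabla v|^2$. Also $v\le1/n$ on the set in \eqref{contra}, and $v\ge1/2$ where $u\ge1/2$. Let
\[
\phi=\chi\,\psi\big(\rho/(Ch)\big)\big(1-\psi(\rho/t)\big),
\]
where $0<t\ll h$ and $C$ is such that the middle factor is $1$ for $s\le h$. Multiply the equation for $v$ by $\phi U$ and integrate by parts. By \eqref{U} and \eqref{sub},
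\begin{equation}\label{test}
n\int\phi U|\nabla v|^2+\int\phi v(2c_1q-C_1b)\frac Hs\le\int\phi|\Phi||\nabla v|+C\int vH\big(|\nabla\phi|+s|L^*\phi|\big).
\end{equation}
We shall use repeatedly that, by \eqref{H},
\[
\int_{\{0<s<h_0\}}\chi\,\frac{qH}s\le C\int_{\{0<s<h_0\}}\chi\,YH\le C .
\]
For instance, the first term on the right of \eqref{test} is at most $\frac n2\int\phi U|\nabla v|^2+C/n$. In the last term, the derivatives of $\chi$ contribute at most $Ch$. Those of the middle factor of $\phi$ contribute at most $C/n$, by \eqref{contra}. The contribution of the third factor tends to zero with $t$, because $b\ge c$ for $s\le t_0$, and so $H\to0$ uniformly as $s\to0$. Using \eqref{contra} again where $s\ge h/\Lambda$, we obtain in the limit
\[
\frac n2\int_{\{0<s<h\}}\chi U|\nabla v|^2+2c_1\int_{\{0<s<h\}}\chi v\frac{qH}s\le C_1\int_{\{0<s<h/\Lambda\}}\chi v\frac{bH}s+\frac Cn+Ch .
\]
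On each $Y$-line, $v(s)\le v(\Lambda s)+\int_s^{\Lambda s}|Yv|$. So \eqref{shift} gives
\[
C_1\int_0^{h/\Lambda}vbH\,\frac{ds}s\le c_1\int_0^hvqH\,\frac{ds}s+C\int_0^hqH|Yv|\,ds .
\]
Integrate this against $\chi\,d\sigma$, and absorb the last term by the Cauchy--Schwarz inequality. We conclude that
\begin{equation}\label{small}
c_1\int_{\{0<s<h\}}\chi v\frac{qH}s\le\frac Cn+Ch .
\end{equation}

Now let $\xi\in F$. By \eqref{decay} there is $c_2$ such that $u(\xi e^{sY})\ge1/2$ for $0<s\le a:=c_2D(\xi)$. By \eqref{contra}, $a<h$. Hence \eqref{H} and \eqref{bsum} give, on the line through $\xi$,
\[
\int_0^hvqH\,\frac{ds}s\ge c\int_0^aYH\,ds=cH(\xi e^{aY})\ge c(\theta,M).
\]
Integrating over $F$ we contradict \eqref{small}, if $h$ and $1/n$ are small in terms of $\theta,M$.
\end{proof}

For $z\in\Om$ let $\Delta_z=\Delta(\xi_1,c_0s(z)/C_0)$, where $\xi_1$ is the point that Lemma \ref{L:prop} associates with $z$.

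\begin{corollary}\label{C:low}
If the hypotheses of Proposition \ref{P:low} hold with $\Delta(\xi_0,R)=\Delta_z$, then $\omega^z(E)\le1-c(\theta,M)$.
\end{corollary}

\begin{proof}
The solution $\omega^{\,\cdot}(\Sigma\setminus E)$ is bounded by $1$. By Lemma \ref{L:int}, half the lower bound of Proposition \ref{P:low} therefore holds on a ball of radius $c(\theta,M)R$. Now apply Lemma \ref{L:prop}.
\end{proof}

\section{Boundary estimates for the Green function}\label{S:green}

This section is devoted to the following converse of Proposition \ref{P:low}.

\begin{proposition}\label{P:up}
Let $z_0\in\Om$ and $0<r_0\le\dist(z_0,\Sigma)$, and let $\mu$ be a positive multiple of $\omega^{z_0}$. Let $F$ be a Borel subset of a surface ball of radius $r_0$, and suppose that
\[
M^{-1}\le r^{1-Q}\mu(\Delta(\xi,r))\le M,\qquad\xi\in F,\quad0<r\le r_0 .
\]
Then
\[
\int_F\int_0^{r_0}\beta(\xi,r)^2\,\frac{dr}r\,d\sigma(\xi)\le C(M)\,r_0^{Q-1}.
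\]
\end{proposition}

In this section constants may depend on $M$, and $G$ is the multiple of the Green function for which $L^*G=\mu$ away from $z_0$. Let $r_1=cr_0$, with $c$ small. We call a pair $(\xi,r)$, with $\xi\in\Sigma$ and $r\le r_1$, \emph{admissible} if $\dist(\xi,F)\le r/8$. For such pairs \eqref{cfms} gives
\begin{equation}\label{lin}
cr\le\sup_{B(\xi,r/2)}G\le\sup_{B(\xi,r)}G\le Cr .
\end{equation}
When we move $(\xi,r)$ to $(0,1)$, we replace $G$ by $r^{-1}G(\xi\delta_r\,\cdot\,)$. By \eqref{hold} and Lemma \ref{L:int}, a sequence of rescaled admissible pairs has a subsequence along which the domains converge and the functions $G$ converge locally uniformly in $B(0,1)$. The proof of \eqref{energy} applies to the limit. Hence the gradients $\nabla G$ converge strongly in $L^2_{loc}$.

\subsection{The oscillation of the parabolic measure}
Let $\bm$ be the vector measure $(\mu,\nu\sigma)$, with $\nu$ as in \eqref{nu}. For a dyadic cube $I$ put $\bm_I=\bm(I)/\sigma(I)$ and
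\[
\var(I)=\sum_{I'}|\bm_{I'}-\bm_I|^2\sigma(I')=\sum_{I'}|\bm_{I'}|^2\sigma(I')-|\bm_I|^2\sigma(I),
\]
where $I'$ runs over the children of $I$. Summing over the cubes of all the systems, define
\[
\gamma(\xi,r)^2=r^{1-Q}\sum_{I\subset\Delta(\xi,r),\ l(I)\le r}\Big(\frac{l(I)}r\Big)^{1-\alpha/2}\var(I).
\]

\begin{lemma}\label{L:gamma}
Let $0<\theta\le1/2$ and $t_k=\theta^kr_1$. Put $\gamma_k(\xi)=\gamma(\xi,t_k)$ if $(\xi,t_k)$ is admissible, and $\gamma_k(\xi)=0$ otherwise. Then $\sum_{k\ge0}\int\gamma_k^2\,d\sigma\le Cr_0^{Q-1}$.
\end{lemma}

\begin{proof}
By Fubini's theorem the sum is at most
\[
C\sum_I\Big(\frac{l(I)}{l(I)+\dist(I,F)}\Big)^{1-\alpha/2}\var(I),
\]
where $l(I)\le r_1$ and $\dist(I,F)\le2r_1$. Fix one system and a generation of side $l_0\in[2r_1,Cr_1]$. Call $I$ \emph{near} if $\dist(I,F)\le l(I)\le l_0$. The near cubes form a bounded number of trees, and $|\bm_I|\le C$ for these cubes and their children. The sum of $\var(I)$ over the near cubes telescopes, and is at most $Cr_0^{Q-1}$.

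Every other cube $I$ in the sum lies in a cube $I_0$ which is not near but has a near parent. These $I_0$ are disjoint, and $\dist(I,F)\ge l(I_0)$. By \eqref{cfms} and \eqref{hold},
\[
|\bm_I|\le C(l(I)/l(I_0))^{\alpha-1},\qquad I\subset I_0 .
\]
Since $|\bm|(I_0)\le C\sigma(I_0)$, the sum of $\var(I)$ over the cubes $I\subset I_0$ of side $l$ is at most $C(l/l(I_0))^{\alpha-1}\sigma(I_0)$. Multiplying by $(l/l(I_0))^{1-\alpha/2}$ and summing over $l$ and $I_0$ completes the proof.
\end{proof}

\subsection{The excess}
For an affine function $\ell$ put $h=G-\ell$ and
\begin{align*}
\cE_0(\xi,r;\ell)^2&=r^{-Q-2}\int_{\Om\cap B(\xi,r)}h^2+r^{-Q-1}\int_{\Delta(\xi,r)}\ell^2\,d\sigma,\\
\cE(\xi,r;\ell)^2&=\cE_0(\xi,r;\ell)^2+r^{-Q}\int_{\Om\cap B(\xi,r)}|\nabla h|^2,\qquad\cE(\xi,r)=\inf_\ell\cE(\xi,r;\ell).
\end{align*}

\begin{lemma}\label{L:slope}
There are $\ve_1,c_3>0$ such that, if $(\xi,r)$ is admissible and $\cE(\xi,r;\ell)\le\ve_1$, then $Y\ell\ge2c_3$ and $|\nabla\ell|\le1/(2c_3)$. In particular $\beta(\xi,r)\le C\cE(\xi,r)$ for all admissible pairs.
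\end{lemma}

\begin{proof}
Let $(\xi,r)=(0,1)$. Since $G$ is bounded and $\Om\cap B(0,1)$ contains a ball of fixed radius, the coefficients of $\ell$ are bounded. If the lower bound failed for all $\ve_1,c_3$, we would obtain a limit with $G=\ell$ in $\Om\cap B(0,1)$, $\ell=0$ on $\Delta(0,1)$ and $Y\ell\le0$. Near the origin $\ell=sY\ell$, so $G\ge0$ forces $\ell\equiv0$. This contradicts \eqref{lin}. For the last assertion use $\ell/Y\ell$ if $\cE(\xi,r)<\ve_1$, and $\beta\le C$ otherwise.
\end{proof}

The next lemma says that $h$ satisfies a Caccioppoli inequality and an approximate Neumann condition.

\begin{lemma}\label{L:cacc}
There is $K>2$ with the following property. Move a pair $(\xi,r)$ with $r\le r_1$ to $(0,1)$. Suppose that $Y\ell\ge c_3$ and $|\nabla\ell|\le1/c_3$, and write $\cE_0,\cE,\gamma$ for $\cE_0(0,1;\ell)$, $\cE(0,1;\ell)$, $\gamma(0,1)$. Then
\begin{equation}\label{cacc}
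\cE(0,1/K;\ell)^2\le C\cE_0^2+C\gamma\cE .
\end{equation}
Moreover, there is a number $\lambda$, with $|\lambda|\le C(\cE_0+\gamma)$, such that for all $\phi\in C_c^\infty(B(0,2/K))$
\begin{equation}\label{neu}
\Big|\int_\Om(hX_0\phi-\nabla h\cdot\nabla\phi)-\lambda\int\phi\,d\sigma\Big|\le C_\phi(\gamma+\cE_0^2).
\end{equation}
\end{lemma}

\begin{proof}
Take a cube $I_0\supset\Delta(0,2/K)$ with $l(I_0)\approx1/K$. We choose $K$ so large that all the sets used below lie in $B(0,1/2)$. Put $a=\nabla\ell$, $\mu'=\mu-(a\cdot\nu)\sigma$ and $\lambda=\mu'(I_0)/\sigma(I_0)$. For a function $g$ on $\Sigma$, let $g_I$ denote its $\sigma$-average over $I$.

\emph{Step 1.} Suppose that $g$ is uniformly continuous and that, for every side $l$,
\begin{equation}\label{nik}
\sum_{I\subset I_0,\ l(I)=l}\int_I|g-g_I|^2d\sigma\le B^2l .
\end{equation}
The dyadic averages of $g$ converge uniformly to $g$. By the orthogonality of martingale differences and the Cauchy--Schwarz inequality,
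\begin{equation}\label{pair}
\Big|\int_{I_0}g\,d\mu'-\lambda\int_{I_0}g\,d\sigma\Big|\le CB\sum_ll^{1/2}\Big(\sum_{I\subset I_0,\ l(I)=l}\var(I)\Big)^{1/2}\le CB\gamma .
\end{equation}
Clearly $g=\phi$ satisfies \eqref{nik} with $B=C_\phi$. We claim that $g=\ell\phi$ satisfies it with $B=C_\phi\cE$.

Let $I$ have side $l$, and fix $\xi_I\in I$. If $K'$ is a large constant, the points $\zeta e^{K'lY}$, $\zeta\in I$, lie in a ball about $\xi_Ie^{K'lY}$ whose radius is a small fraction of $K'l$. The oscillation estimate of Lemma \ref{L:int} applies there to the solution $h$ of $L^*h=0$. Also $h(\zeta e^{K'lY})-h(\zeta)$ is the integral of $Yh$ along a segment. Together these give
\[
\int_I|h-h_I|^2d\sigma\le Cl\int_{\Om\cap B(\xi_I,Cl)}|\nabla h|^2 .
\]
For fixed $l$ these balls have bounded overlap. Since $\ell=-h$ on $\Sigma$ and $\phi$ is Lipschitz, the claim follows.

\emph{Step 2.} For $i=1,2$ we have $\int_{\{\ell>0\}}\ell^iX_0\phi=0$, because $X_0\ell=0$. On the $Y$-line through $\zeta\in\Sigma$, the sets $\Om$ and $\{\ell>0\}$ differ by a segment on which $|\ell|\le|\ell(\zeta)|$. The part of this segment in the support of $\phi$ has length at most $C\min\{1,|\ell(\zeta)|\}$. Hence
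\begin{equation}\label{drift}
\Big|\int_\Om\ell X_0\phi\Big|\le C_\phi\min\{\cE_0,\cE_0^2\},\qquad\Big|\int_\Om\ell^2X_0\phi\Big|\le C_\phi\cE_0^2 .
\end{equation}
By \eqref{riesz} and \eqref{nu},
\begin{align*}
\int\phi\,d\mu'&=\int_\Om(hX_0\phi-\nabla h\cdot\nabla\phi)+\int_\Om\ell X_0\phi\\
&=\int_\Om hL\phi-\int\ell\,\nu\cdot\nabla\phi\,d\sigma+\int_\Om\ell X_0\phi .
\end{align*}
The first line, with \eqref{pair} and \eqref{drift}, gives \eqref{neu}. Now fix a cutoff $\phi\ge0$ equal to $1$ on $B(0,1/K)$. The second line is bounded by $C\cE_0$, so \eqref{pair} gives $|\lambda|\le C(\cE_0+\gamma)$.

\emph{Step 3.} Again by \eqref{riesz} and \eqref{nu},
\begin{align*}
\int\ell\phi\,d\mu&=\int G\ell\,L\phi-2\int\phi\,a\cdot\nabla G,\\
\int\ell\phi\,a\cdot\nu\,d\sigma&=-\int_\Om\big(|a|^2\phi+\ell\,a\cdot\nabla\phi\big).
\end{align*}
Combining these with \eqref{energy}, we obtain
\[
2\int_\Om|\nabla h|^2\phi=\int_\Om h^2L\phi+2\int\ell\phi\,d\mu'+\int\ell^2\nu\cdot\nabla\phi\,d\sigma-\int_\Om\ell^2X_0\phi .
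\]
By Step 1 the second term on the right is at most $C|\lambda|\cE_0+C\gamma\cE$. The others are at most $C\cE_0^2$. This proves \eqref{cacc}.
\end{proof}

\subsection{The Neumann problem and the decay of the excess}

\begin{lemma}\label{L:neu}
Let $\ell$ be affine, with $\ell(0)=0$ and $|\nabla\ell|=1$, and let $B_t^+=B(0,t)\cap\{\ell>0\}$. Suppose that $h,\nabla h\in L^2(B_1^+)$ and
\[
\int_{B_1^+}(hX_0\phi-\nabla h\cdot\nabla\phi)=0,\qquad\phi\in C_c^\infty(B(0,1)).
\]
Then there is an affine $\ell'$ such that $|h-\ell'|\le Ct^2\|h\|_{L^2(B_1^+)}$ in $B_t^+$ for $0<t\le c$.
\end{lemma}

\begin{proof}
In the estimates below the norm on the left is taken in $L^2(B_t^+)$ and the one on the right in $L^2(B_{t'}^+)$, with $t<t'\le1$. The constants depend on $t,t'$ but not on $\ell$.

The class of weak solutions is locally invariant under left translations by the normal subgroup $\mathbb V=\{\ell=0\}$. After averaging over such translations, $h$ belongs locally to the Euclidean space $W^{1,2}$, and $h\phi^2$ is an admissible test function. Since $X_0$ is tangent to $\mathbb V$, we get $\|\nabla h\|\le C\|h\|$. This estimate survives the removal of the averaging.

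Integration along the flow of $\nabla\ell\cdot\nabla$ now bounds the norm of $h$ over $\{0<\ell<\ve\}$ by $C\ve^{1/2}\|h\|$. In $\{\ell>\ve\}$, Lemma \ref{L:int} bounds the Euclidean gradient of $h$ by $C\ve^{-C}\|h\|$. Let $W$ be a unit vector in the Lie algebra of $\mathbb V$, and put $d_yh(z)=h(e^{yW}z)-h(z)$. Optimizing in $\ve$, we find $\vartheta>0$ such that, for small $y$,
\[
\|d_yh\|\le C|y|^\vartheta\|h\| .
\]
This applies to all weak solutions, in particular to $d_yh$. So a bound $\|d_yh\|\le C|y|^\varkappa\|h\|$ implies $\|d_y^2h\|\le C|y|^{\varkappa+\vartheta}\|h\|$. If $\varkappa+\vartheta\ne1$, iterating the identity $2d_y=d_{2y}-d_y^2$ then improves $\varkappa$ to $\min\{\varkappa+\vartheta,1\}$, as in \cite[Lemma 5.6]{CC}. Taking $\vartheta$ irrational, after finitely many steps we reach $\|d_yh\|\le C|y|\|h\|$.

Thus the right-invariant derivatives of $h$ along $\mathbb V$ are weak solutions with norm at most $C\|h\|$. By induction, all tangential derivatives of $h$ are bounded in $L^2$. After an orthogonal change of the basis $X_1,\dots,X_m$, the equation $L^*h=0$ expresses the second transversal derivative through tangential ones. Hence $h$ is smooth up to $\mathbb V$, with bounds. Taylor's formula completes the proof.
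\end{proof}

\begin{lemma}\label{L:decay}
There are $\theta\in(0,1/16]$ and $\ve_0,C_2>0$ such that, if $(\xi,r)$ is admissible and $\cE(\xi,r)<\ve_0$, then
\[
\cE(\xi,\theta r)\le\tfrac12\cE(\xi,r)+C_2\gamma(\xi,r).
\]
\end{lemma}

\begin{proof}
Fix a small $\theta$, and suppose that the statement fails for $\ve_0=1/n$, $C_2=n$ and every $n$. Move the corresponding pairs to $(0,1)$ and denote their excesses by $\eta_n$. Since $\cE(0,\theta)\le C_\theta\eta_n$, we have $0<\eta_n\to0$ and $\gamma(0,1)=o(\eta_n)$.

Choose $\ell_n$ with $\cE(0,1;\ell_n)\le2\eta_n$, and put $h_n=(G_n-\ell_n)/\eta_n$. Along a subsequence, $\ell_n\to\ell$ with $Y\ell\ge2c_3$, and the domains $\Om_n$ converge. In $B'=B(0,2/K)$ the limit domain is $\{\ell>0\}$. By Lemma \ref{L:int} we may assume that $h_n\to h$ in $C^\infty_{loc}(B'\cap\{\ell>0\})$. For $\zeta\in\Sigma_n$,
\begin{equation}\label{line}
|h_n(\zeta e^{tY})-h_n(\zeta)|^2\le t\int_0^t|Yh_n(\zeta e^{t'Y})|^2dt' .
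\end{equation}
The traces and the gradients of the $h_n$ are bounded in $L^2$. So the integrals of $h_n^2$ and $|\nabla h_n|$ over $B'\cap\{0<s_n<t\}$ are at most $Ct^{1/2}$. We may therefore divide \eqref{neu} by $\eta_n$ and pass to the limit:
\[
\int_{\{\ell>0\}}(hX_0\phi-\nabla h\cdot\nabla\phi)=\lambda\int\phi\,d\sigma,\qquad|\lambda|\le C .
\]
The function $\ell$ satisfies the same identity with $|\nabla\ell|^2/Y\ell$ in place of $\lambda$. Subtracting a bounded multiple of $\ell$ and applying Lemma \ref{L:neu}, we find an affine $\ell'$ with $|h-\ell'|\le Ct^2$ in $B_t^+$ for small $t$.

Let $\tilde\ell_n=\ell_n+\eta_n\ell'$. The convergence in the interior and \eqref{line} give
\[
\limsup_n\eta_n^{-1}\cE_0(0,K\theta;\tilde\ell_n)\le C\theta .
\]
Moreover $\gamma(0,K\theta)\,\cE(0,K\theta;\tilde\ell_n)=o(\eta_n^2)$. By \eqref{cacc} at scale $K\theta$, we get $\limsup_n\eta_n^{-1}\cE(0,\theta)\le C\theta$, with $C$ independent of $\theta$. This is a contradiction if $C\theta<1/2$.
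\end{proof}

\subsection{Existence of flat balls}

\begin{lemma}\label{L:flat}
For every $\ve>0$ there is $\eta>0$ with the following property. If $(\xi,r)$ is admissible, there are $\zeta\in\Delta(\xi,r/2)$ and $t\in[\eta r,r/2]$ such that either $(\zeta,t)$ is not admissible or $\cE(\zeta,t)\le\ve$.
\end{lemma}

\begin{proof}
Suppose that this fails for $\eta=1/n$ and every $n$. We rescale and pass to a limit $(\Om,G)$. By \eqref{lin} and the strong convergence of the gradients,
\begin{equation}\label{limit}
ct\le\sup_{B(\zeta,t)}G\le Ct,\qquad\cE(\zeta,t)\ge c\ve,
\end{equation}
for all $\zeta\in\Delta(0,1/2)$ and $0<t<1/4$.

For large $A$, the minimum of $f(w)+A|w|^2$ over a fixed compact neighborhood of $0$ in $\W$ is attained at a point $w_0$ close to $0$. Here $|w|$ is a Euclidean norm in exponential coordinates. Let $\xi_0\in\Sigma$ be the point over $w_0$, and set
\[
\Psi(we^{yY})=y-f(w_0)+A|w|^2-A|w_0|^2 .
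\]
Then $\Psi$ is smooth, $\Psi(\xi_0)=0$, and $\Psi\ge s$ near $\xi_0$. Put
\[
\lambda=\limsup_{\Om\ni z\to\xi_0}\frac{G(z)}{\Psi(z)} .
\]
By \eqref{limit}, $G\le Cs$ in $\Om$ near $\xi_0$, so $\lambda<\infty$. Since $\Psi=O(t)$ on $B(\xi_0,t)$, the lower bound in \eqref{limit} gives $\lambda>0$.

Take $z_i\to\xi_0$ along which the ratio tends to $\lambda$. The quotients $\Psi(z_i)/s(z_i)$ are bounded. Move $(\pi(z_i),s(z_i))$ to $(0,1)$, and rescale $\Psi$ in the same way as $G$. By Taylor's formula, a subsequence of the rescaled $\Psi$ converges to an affine function $\ell$. The rescaled domains and solutions converge to a pair $(\Om',G')$, defined on all of $\G$, whose excess is still bounded below on every ball centered on $\pa\Om'$.

Now $\lambda\ell-G'$ is a nonnegative solution of the adjoint equation in $\Om'$, and it vanishes at $e^Y\in\Om'$. By Lemma \ref{L:prop} it vanishes in $\Om'\cap B(\xi_1,c_0)$ for some $\xi_1\in\pa\Om'$. By continuity $\ell=0$ on $\pa\Om'\cap B(\xi_1,c_0)$. The excess of this ball is zero, a contradiction.
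\end{proof}

\begin{proof}[Proof of Proposition \ref{P:up}]
Take $\theta,\ve_0,C_2$ from Lemma \ref{L:decay}, and $t_k,\gamma_k$ from Lemma \ref{L:gamma}. Put $e_k(\xi)=\min\{\cE(\xi,t_k),\ve_0\}^2$ if $(\xi,t_k)$ is admissible, and $e_k(\xi)=0$ otherwise. Let
\[
d_k=e_k-e_{k+1}+2C_2^2\gamma_k^2 .
\]
If $(\xi,t_{k+1})$ is admissible, so is $(\xi,t_k)$. Hence Lemma \ref{L:decay} shows that $d_k\ge0$ everywhere, and that $d_k\ge e_k/2$ where $e_k<\ve_0^2$. By telescoping and Lemma \ref{L:gamma},
\begin{equation}\label{drops}
\sum_{k\ge0}\int d_k\,d\sigma\le Cr_0^{Q-1}.
\end{equation}

Suppose now that $k\ge1$ and $e_k(\xi)=\ve_0^2$. For $\xi'\in\Delta(\xi,t_k)$, the pair $(\x i',t_{k-1})$ is admissible and $B(\xi,t_k)\subset B(\xi',t_{k-1})$. Therefore
\[
e_{k-1}(\xi')\ge c_*:=\theta^{Q+2}\ve_0^2 .
\]
Apply Lemma \ref{L:flat} to $(\xi,t_k)$, with a small $\ve$, to obtain $(\zeta,t)$. Choose $j$ with $\theta t/2<t_j\le t/2$. Then $k<j\le k+n_0$, where $n_0$ depends only on $\eta$ and $\theta$. Let $\xi'\in\Delta(\zeta,t/16)$. If $(\zeta,t)$ is not admissible, then $e_j(\xi')=0$. Otherwise $e_j(\xi')\le C\ve^2$, which is at most $c_*/2$ for a suitable fixed $\ve$. In both cases $\sum_{i=k-1}^{k+n_0}d_i\ge c_*/2$ on $\Delta(\zeta,t/16)$.

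We have thus shown that, for all $\xi\in\Sigma$ and $k\ge1$,
\[
e_k(\xi)\le2d_k(\xi)+Ct_k^{1-Q}\int_{\Delta(\xi,t_k)}\sum_{i=k-1}^{k+n_0}d_i\,d\sigma .
\]
By Fubini's theorem and \eqref{drops}, $\sum_{k\ge1}\int e_k\,d\sigma\le Cr_0^{Q-1}$. Finally, for $\xi\in F$ all the pairs $(\xi,t_k)$ are admissible. So \eqref{mono} and Lemma \ref{L:slope} give $\int_0^{r_0}\beta(\xi,r)^2\,dr/r\le C+C\sum_{k\ge1}e_k(\xi)$, and the proposition follows.
\end{proof}

\section{Absolute continuity and reverse H\"older inequalities}\label{S:rh}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $E\subset\{J\le M\}$ be compact, with $\sigma(E)=0$. If $\xi'\in E$ is nearest to $\xi\in\Sigma$, then $\beta(\xi,r)\le C\beta(\xi',2r)$ for $r\ge\dist(\xi,E)$. Corollary \ref{C:low} therefore applies with $F=\Delta_z\setminus E$, and gives $\omega^z(E)\le1-c(M)$ whenever $s(z)\le1$. Let $\tau_n$ be the first time at which $s(Z_t)\le1/n$. By the martingale convergence theorem, $\omega^{Z_{\tau_n}}(E)\to\one_E(Z_\tau)$ almost surely. Hence $\omega^z(E)=0$ for all $z$. By inner regularity, $\omega^z\ll\sigma$ on $\cR$.

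Next let $k$ be the density of the absolutely continuous part of $\omega^z$. At $\sigma$-almost every point of $\{k>0\}$, the ratio $\omega^z(\Delta(\xi,r))/\sigma(\Delta(\xi,r))$ has a finite positive limit as $r\to0$. So, up to a $\sigma$-null set, $\{k>0\}$ is a countable union of sets to which Proposition \ref{P:up} applies. Thus $k=0$ almost everywhere outside $\cR$, and $\omega^z$ is singular there.

It remains to show that a compact set $F\subset\{J\le M\}$ with $\sigma(F)>0$, contained in a surface ball of radius one, has positive parabolic measure for some pole. Let $O_j$ be the open $1/j$-neighborhood of $F$ in $\Sigma$. Proposition \ref{P:low}, with $E=\Sigma\setminus O_j$, gives points $z_j$ in a fixed compact subset of $\Om$ such that $\omega^{z_j}(O_j)\ge c$, with $c>0$ independent of $j$. For a limit point $z$ we have $\omega^z(O_i)\ge c$ for every $i$. Hence $\omega^z(F)\ge c$.
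\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
\emph{Sufficiency of} (i). By Chebyshev's inequality, Corollary \ref{C:low} and inner regularity, there is $c_4\in(0,1)$ such that for all Borel sets $E\subset\Sigma$ and all $z\in\Om$,
\begin{equation}\label{crit}
\sigma(E\cap\Delta_z)\le\tfrac12\sigma(\Delta_z)\quad\Longrightarrow\quad\omega^z(E)\le1-c_4 .
\end{equation}
This is the criterion of Bennewitz and Lewis \cite{BL}. We give a direct proof that it improves itself. Put
\[
\cM g(\xi)=\sup_{t>0}t^{1-Q}\int_{\Delta(\xi,t)}|g|\,d\sigma,\qquad\cM_z(E)=\sup_{t\ge s(z)}t^{1-Q}\sigma(E\cap\Delta(\pi(z),t)).
\]
The second quantity is continuous in $z$. We claim that, for some $\vartheta\in(0,1)$,
\begin{equation}\label{power}
\omega^z(E)\le C\cM_z(E)^\vartheta .
\end{equation}
By outer regularity we may take $E$ relatively open. Let $\varpi(\lambda)$ be the supremum of $\omega^z(E)$ over the points with $\cM_z(E)\le\lambda$. It suffices to find $\eta,c\in(0,1)$ such that $\varpi(\eta\lambda)\le(1-c)\varpi(\lambda)$ for all $\lambda\le c$.

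Suppose that $\cM_z(E)\le\eta\lambda$, and let $\tau'$ be the first time at which $\cM_{Z_t}(E)=\lambda$. Since $E$ is open and $\lambda$ is small, $Z_\tau\in E$ implies $\tau'<\tau$. Hence
\[
\omega^z(E)\le\mathbb P_z(\tau'<\tau)\,\varpi(\lambda).
\]
By \eqref{decay} there is $K$ such that $\omega^{z'}(\Delta(\pi(z'),Ks(z')))\ge1-c_4/2$ for all $z'\in\Om$. If $\cM_{z'}(E)=\lambda$, this surface ball lies in $O=\{\cM\one_E>c_K\lambda\}$. On the other hand, if $\eta$ is small, only radii less than $s(z)$ are relevant to $O\cap\Delta_z$. The weak $(1,1)$ inequality then gives
\[
\sigma(O\cap\Delta_z)\le C_K\eta\,s(z)^{Q-1}\le\tfrac12\sigma(\Delta_z).
\]
By \eqref{crit} and the strong Markov property, $(1-c_4/2)\,\mathbb P_z(\tau'<\tau)\le\omega^z(O)\le1-c_4$. This proves \eqref{power}.

Fix $p_0>1/\vartheta$. If $d(z,\xi)<2s(z)$, then $\cM_z(E)\le C\cM\one_E(\xi)$. Applying \eqref{power} to the level sets of $|g|$, we get
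\[
N(u_g)\le C\int_0^\infty\min\big\{1,\lambda^{-p_0}\cM(|g|^{p_0})\big\}^\vartheta\,d\lambda\le C\,\cM(|g|^{p_0})^{1/p_0}.
\]
This proves the estimate in (ii) for all $p>p_0$ and all $g\in L^p(\sigma)$. Continuous compactly supported data are attained continuously, by \eqref{decay}. The last assertion of the theorem follows by density.

To prove (iii), let $E\subset\Delta(\xi,r)$ and $z\in\Om\setminus B(\xi,2r)$. At points $z'\in\Om$ with $d(z',\xi)=2r$ we have $\cM_{z'}(E)\le Cr^{1-Q}\sigma(E)$. By \eqref{hit}, \eqref{power} and the strong Markov property,
\[
\omega^z(E)\le C\big(r^{1-Q}\sigma(E)\big)^\vartheta\,\omega^z(\Delta(\xi,Cr)).
\]
Taking $E=\Delta(\xi,r)\cap\{k^z>\lambda\}$ and integrating in $\lambda$, we obtain (iii) for $1<p<1/(1-\vartheta)$, with $\Delta(\xi,Cr)$ on the right. Covering $\Delta(\xi,r)$ by a bounded number of balls of radius $r/C$ replaces $Cr$ by $2r$.

\emph{Necessity of} (i). Assume (ii) or (iii). We first show that every surface ball $\Delta(\xi_0,R)$ contains a set of measure at least $cR^{Q-1}$ on which
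\begin{equation}\label{big}
\int_0^R\beta(\xi,r)^2\,\frac{dr}r\le C .
\end{equation}
Let $\xi_0=0$ and $R=1$. By \eqref{decay}, $\omega^z(\Delta(0,1/2))\ge1/2$ for $z=e^{cY}$. Put $r_0=\kappa s(z)/4$. There is a surface ball $\Delta'\subset\Delta(0,1)$ of radius $r_0$ with $\omega^z(\Delta')\ge c$. Under either hypothesis $\omega^z=k^z\sigma$, and $\|k^z\|_{L^{p_1}(\Delta')}\le C$ for some $p_1>1$. Under (ii) this follows by duality, because $|u_g(z)|\le N(u_g)$ on $\Delta(0,s(z))$.

Consider the set of $\xi\in\Delta'$ such that $\omega^z(\Delta(\xi,r))>Mr^{Q-1}$ for some $r$. Its $\sigma$-measure is at most $C/M$, so its parabolic measure is at most $CM^{-1+1/p_1}$. The set of $\xi\in\Delta'$ such that $\omega^z(\Delta(\xi,r))<M^{-1}r^{Q-1}$ for some $r\le r_0$ has parabolic measure at most $C/M$, by the Vitali covering lemma. For large $M$, the remaining part $F$ of $\Delta'$ has $\omega^z(F)\ge c$. By H\"older's inequality, $\sigma(F)\ge c$. Proposition \ref{P:up} now gives \eqref{big} on half of $F$.

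We conclude by the John--Nirenberg argument, as in \cite{DS}. Fix one dyadic system and put $a(I)=\inf_{\xi\in I}\beta(\xi,Kl(I))^2$, with $K$ large. By \eqref{mono} and \eqref{big}, there is $M'$ such that $\sum_{\xi\in I\subset I_0}a(I)\le M'$ on a fixed fraction of every cube $I_0$. So the maximal cubes $I\subset I_0$ with $\sum_{I\subset I'\subset I_0}a(I')>M'$ have total measure at most $(1-c)\sigma(I_0)$. The cubes contained in none of them contribute at most $M'\sigma(I_0)$ to $\sum_{I\subset I_0}a(I)\sigma(I)$. By iteration, the whole sum is at most $M'\sigma(I_0)/c$. In view of \eqref{mono}, this gives \eqref{carl}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:heis}]
Here $Q=2n+4$. Define
\[
\beta_*(\xi,r)^2=r^{-Q-3}\int_{\Delta(\xi,r)}\int_{-r^2}^{r^2}|f(w,t+h)-f(w,t)|^2\,dh\,d\sigma .
\]
By Fubini's theorem, \eqref{half} is equivalent to \eqref{carl} with $\beta_*$ in place of $\beta$. The points of $\Sigma$ over $(w,t)$ and $(w,t+h)$ are at distance at most $C|h|^{1/2}$. If $Y\ell=1$, the values of $\ell$ at these two points differ by $f(w,t+h)-f(w,t)$. Hence $\beta_*(\xi,r)\le C\beta(\xi,Cr)$, and regularity implies \eqref{half}.

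Conversely, each time slice $\Sigma_{t'}$ is an intrinsic Lipschitz graph in $\mathbb H^n$, with a uniform constant. Let $\beta_{t'}(w,r)$ be its coefficient at the point over $w$. If $\xi$ lies over $(w,t)$, we test $\beta(\xi,r)$ with the optimal affine function for the slice $\Sigma_{t'}$, and average in $t'$. This gives
\[
\beta(\xi,r)^2\le C\beta_*(\xi,Cr)^2+Cr^{-2}\int_{|t'-t|<r^2}\beta_{t'}(w,Cr)^2\,dt' .
\]
The strong geometric lemma of Chousionis, Li and Young \cite{CLY} states that intrinsic Lipschitz graphs in $\mathbb H^n$, $n\ge2$, satisfy \eqref{carl} in $\mathbb H^n$, with a bound depending only on $n$ and the Lipschitz constant. Their coefficients use the normalization $|\nabla\ell|=1$, and they dominate ours up to a constant. Indeed, by compactness, $|\nabla\ell|=1$ and $\int_{\Delta(0,1)}\ell^2d\sigma\le c$ force $|Y\ell|\ge c$, since otherwise a limit of such functions would vanish on an open set. By Fubini's theorem, \eqref{half} thus implies that $\Sigma$ is regular. The corollary now follows from Theorem \ref{T2}.
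\end{proof}

\begin{thebibliography}{BHMN}

\bibitem[BL]{BL} B. Bennewitz and J. L. Lewis, \emph{On weak reverse H\"older inequalities for nondoubling harmonic measures}, Complex Var. Theory Appl. 49 (2004), 571--582.

\bibitem[BJ]{BJ} C. J. Bishop and P. W. Jones, \emph{Harmonic measure, $L^2$ estimates and the Schwarzian derivative}, J. Anal. Math. 62 (1994), 77--113.

\bibitem[Bo]{Bo} J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier 19 (1969), 277--304.

\bibitem[BHMN]{BHMN} S. Bortz, S. Hofmann, J. M. Martell and K. Nystr\"om, \emph{Solvability of the $L^p$ Dirichlet problem for the heat equation is equivalent to parabolic uniform rectifiability in the case of a parabolic Lipschitz graph}, Invent. Math. 239 (2025), 165--217.

\bibitem[Ca]{Ca} L. A. Caffarelli, \emph{A Harnack inequality approach to the regularity of free boundaries, II}, Comm. Pure Appl. Math. 42 (1989), 55--78.

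\bibitem[CC]{CC} L. A. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc., 1995.

\bibitem[CGN]{CGN} L. Capogna, N. Garofalo and D.-M. Nhieu, \emph{Mutual absolute continuity of harmonic and surface measures for H\"ormander type operators}, Proc. Sympos. Pure Math. 79 (2008), 49--100.

\bibitem[CLY]{CLY} V. Chousionis, S. Li and R. Young, \emph{The strong geometric lemma for intrinsic Lipschitz graphs in Heisenberg groups}, J. Reine Angew. Math. 784 (2022), 251--274.

\bibitem[D]{D} B. E. J. Dahlberg, \emph{Estimates of harmonic measure}, Arch. Rational Mech. Anal. 65 (1977), 275--288.

\bibitem[DS]{DS} G. David and S. Semmes, \emph{Analysis of and on uniformly rectifiable sets}, Amer. Math. Soc., 1993.

\bibitem[DeS]{DeS} D. De Silva, \emph{Free boundary regularity for a problem with right hand side}, Interfaces Free Bound. 13 (2011), 223--238.

\bibitem[FS]{FS} E. Fabes and S. Salsa, \emph{Estimates of caloric measure and the initial-Dirichlet problem for the heat equation in Lipschitz cylinders}, Trans. Amer. Math. Soc. 279 (1983), 635--650.

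\bibitem[FKP]{FKP} R. Fefferman, C. Kenig and J. Pipher, \emph{The theory of weights and the Dirichlet problem for elliptic equations}, Ann. of Math. 134 (1991), 65--124.

\bibitem[F]{F} G. B. Folland, \emph{Subelliptic estimates and function spaces on nilpotent Lie groups}, Ark. Mat. 13 (1975), 161--207.

\bibitem[FSS]{FSS} B. Franchi, R. Serapioni and F. Serra Cassano, \emph{Intrinsic Lipschitz graphs in Heisenberg groups}, J. Nonlinear Convex Anal. 7 (2006), 423--441.

\bibitem[GM]{GM} N. Garofalo and I. H. Munive, \emph{Estimates of the Green function and the initial-Dirichlet problem for the heat equation in sub-Riemannian spaces}, Ann. Mat. Pura Appl. 197 (2018), 79--108.

\bibitem[HS]{HS} W. Hebisch and A. Sikora, \emph{A smooth subadditive homogeneous norm on a homogeneous group}, Studia Math. 96 (1990), 231--236.

\bibitem[HL1]{HL1} S. Hofmann and J. L. Lewis, \emph{$L^2$ solvability and representation by caloric layer potentials in time-varying domains}, Ann. of Math. 144 (1996), 349--420.

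\bibitem[HL2]{HL2} S. Hofmann and J. L. Lewis, \emph{The Dirichlet problem for parabolic operators with singular drift terms}, Mem. Amer. Math. Soc. 151 (2001).

\bibitem[H]{H} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. 119 (1967), 147--171.

\bibitem[HK]{HK} T. Hyt\"onen and A. Kairema, \emph{Systems of dyadic cubes in a doubling metric space}, Colloq. Math. 126 (2012), 1--33.

\bibitem[KW]{KW} R. Kaufman and J.-M. Wu, \emph{Parabolic measure on domains of class Lip $\frac12$}, Compositio Math. 65 (1988), 201--207.

\bibitem[KP]{KP} C. Kenig and J. Pipher, \emph{The Dirichlet problem for elliptic equations with drift terms}, Publ. Mat. 45 (2001), 199--217.

\bibitem[LU]{LU} E. Lanconelli and F. Uguzzoni, \emph{On the Poisson kernel for the Kohn Laplacian}, Rend. Mat. Appl. 17 (1997), 659--677.

\bibitem[LM]{LM} J. L. Lewis and M. Murray, \emph{The method of layer potentials for the heat equation in time-varying domains}, Mem. Amer. Math. Soc. 114 (1995).

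\bibitem[LN]{LN} M. Litsg\aa rd and K. Nystr\"om, \emph{On the fine properties of parabolic measures associated to strongly degenerate parabolic operators of Kolmogorov type}, Adv. Math. 387 (2021).

\bibitem[N]{N} K. Nystr\"om, \emph{The $A_\infty$-property of the Kolmogorov measure}, Anal. PDE 10 (2017), 1709--1756.

\bibitem[OV]{OV} T. Orponen and M. Villa, \emph{Sub-elliptic boundary value problems in flag domains}, arXiv:2006.08293.

\bibitem[SV]{SV} D. W. Stroock and S. R. S. Varadhan, \emph{On the support of diffusion processes with applications to the strong maximum principle}, Proc. Sixth Berkeley Symposium, vol. III (1972), 333--359.

\bibitem[P1]{P1} \emph{The Heisenberg analogue of Dahlberg's conjecture}, preprint, arXiv:2612.44642.

\bibitem[P2]{P2} \emph{Uniform rectifiability, Carleson measure estimates, and $\ve$-approximation in the Heisenberg group}, preprint, arXiv:2612.48081.

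\end{thebibliography}
\end{document}
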